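\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator*{\Ex}{\mathbb{E}}

\title{Quantum Circuits for $\ENP$ Need Superlinear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that some language in $\ENP$ (time $2^{O(n)}$ with an $\NP$ oracle)
requires bounded-error quantum circuits of size $\Omega(n\sqrt{\log n})$.
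To our knowledge, this is the first superlinear lower bound for this class against
unrestricted quantum circuits.
It holds at every large input length, on average, for arbitrary two-qubit gates,
and in the presence of a small linear number of advice qubits.
The proof combines the recent subexponential algorithm for contracting tensor networks
with a new constant-query PCP. Once a few of its coins are fixed, the verifier of this PCP
has a number of wires linear in the length of its queries.
\end{abstract}

\section{Introduction}

Is there an explicit Boolean function that quantum circuits of linear size cannot compute?
Almost every function needs exponentially many gates, yet even for classical circuits the
best bound for a function in $\mathsf{P}$ is $3.1n-o(n)$ \cite{LY22}.
One therefore asks for the smallest class that provably contains a hard function.
For quantum circuits, the known answers come from counting.
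Aaronson \cite{Aar06} showed that $\PP$ has no quantum circuits of any fixed polynomial size,
and Yirka \cite{Yir25} completed the proof for circuits with quantum advice.
These hard languages are not known to be computable in time $2^{O(n)}$, even with an $\NP$ oracle.
Direct diagonalization is also too slow, since there are $2^{\Theta(n\log n)}$ ways to wire a
circuit of linear size.

Until this year, a superlinear bound for $\ENP$ was open for classical circuits too, and it
fails relative to an oracle \cite{Wil85}.
Then OpenAI \cite{Ope26} and Anthropic \cite{Ant26} refuted the Exponential Time Hypothesis by
counting the solutions of a size-$w$ constraint system in time $2^{O(w/\sqrt{\log w})}$.
Through Williams's algorithmic method \cite{Wil13} and the local reductions of \cite{JMV15},
this gives a language in $\ENP$ that requires $\Omega(n\sqrt{\log n})$ Boolean gates, in the
worst case and at infinitely many lengths \cite[Corollary 1.4]{Ope26}.
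Wu and Wang \cite{WW26} extended the bound to some gates of unbounded fan-in.
The new algorithms also simulate quantum circuits of nearly linear size in subexponential
time \cite{MLYBB26,Eq26}.

However, a quantum lower bound does not follow by putting these facts together.
The classical argument guesses a circuit that encodes a satisfying assignment to a formula with
exponentially many clauses, and checks that the number of violated clauses is zero.
A single violated clause is invisible behind the error of a bounded-error circuit.
Making the error exponentially small multiplies the size by $n$, while the algorithm can absorb
only a factor of $\sqrt{\log n}$.
The usual remedy is to replace the formula by a probabilistically checkable proof (PCP)
\cite{Wil13,BV14,CW19}.
But the verifier then becomes part of the circuit to be simulated, and the PCPs used in those works
spend $\poly(n)$ queries or $\poly(n)$ gates, which is again too much.

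Here we remove this obstacle.
We show (Theorem~\ref{thm:main}) that for every $\varepsilon>0$ there are a constant $c>0$ and a
language $L\in\ENP$ such that, for all large $n$, no quantum circuit of size $cn\sqrt{\log n}$
outputs $L(x)$ with probability $1/2+\varepsilon$ on a uniformly random $x\in\bits^n$.
There is no restriction on depth, geometry, or ancillas.
The gates may be arbitrary unitaries on up to $n^{4/5}$ qubits, each charged for the number of qubits it touches.
The circuit may also receive $cn$ qubits of arbitrary advice, and it may postselect on an event of
probability at least $2^{-n^2}$ before it sees its input.

The main technical step is a PCP suited to this budget (Lemma~\ref{lem:pcp}).
It makes a constant number of queries to a proof with $\ell$-bit addresses, and after a short part of
its randomness is fixed, its verifier has $O(\ell)$ wires.
Its components are standard: a low-degree test \cite{ALMSS98,FS95}, a zero test
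\cite{Alo99,BS08}, and composition with a PCP of proximity \cite{BGHSV06,DR06}.
The point is to arrange them so that the verifier does almost no computation.
Its addresses are computed on independent blocks of $O(\sqrt{\ell})$ bits, and everything else,
including the evaluation of the arithmetized formula, is delegated to the prover.
We then evaluate the verifier together with a guessed quantum circuit as a ratio of tensor
contractions. As in \cite{Yir25} (see also \cite{MPR26}), postselection is harmless because the
denominator does not depend on the input.

Our bound has the same order as the Boolean bound of \cite{Ope26}, and it strengthens that bound
classically as well, since it covers randomized circuits, the average case, and all large input lengths.
For the last two features we follow Chen, Lyu, and Williams \cite{CLW20} and Levin \cite{Lev87}.
The result is incomparable with the bounds for $\PP$ in \cite{Aar06,Yir25}, which reach every fixed
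polynomial and place no separate limit on the advice.

\section{Preliminaries}

This section fixes the circuit model and states the outside results that we use.
Logarithms are to base two, and distances between strings or functions are relative Hamming distances.

\paragraph{Circuits}
A \emph{gate} is an arbitrary unitary on some set of qubits, and its \emph{arity} is the number of those qubits.
The \emph{size} of a circuit is the sum of the arities of its gates.
For two-qubit gates, this is twice the gate count.

\begin{definition}
An \emph{assisted circuit} $C$ on $n$-bit inputs has two stages.
\begin{enumerate}
\item The \emph{preparation} starts from a pure advice state and ancillas in the state $|0\rangle$.
It applies gates and then postselects some qubits on the outcome $0$. These qubits are not used again.
\item The \emph{evaluation} receives the remaining qubits and the input $|x\rangle$.
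It applies gates and measures one qubit. The outcome is the random bit $C(x)$.
\end{enumerate}
The size of $C$ counts both stages. Its \emph{postselection probability}, which must be positive,
is the probability of the event selected in the first stage.
\end{definition}

An ordinary quantum circuit is an assisted circuit with an empty preparation.
Mixed advice can be purified by doubling its length.

\paragraph{Tensor networks}
A \emph{network} is a multigraph, possibly with loops, in which each edge carries a bit and each vertex
has an explicit table assigning a number to every setting of its incident bits.
Its \emph{value} is the sum, over all settings of the edges, of the product of the selected entries.
Our lower bound rests on the following theorem from a recent preprint.

\begin{theorem}[{\cite[Theorem D.1]{Ope26}; see also the restatement in \cite[Section 2]{WW26}}]\label{thm:contract}
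The value of a network with at most $w$ edges, at most $w$ vertices, degrees at most $w^{9/10}$,
and entries in $\bits$ can be computed deterministically in time $2^{O(w/\sqrt{\log w})}$.
\end{theorem}

The cited form concerns bipartite networks and gives the value modulo $2^p$ for $p=O(w)$.
To obtain the form above, subdivide each edge with an equality vertex and take $p=w+1$.
We need complex entries of high precision, since compiling to a fixed gate set by the Solovay--Kitaev
theorem would cost more than $\sqrt{\log n}$. The generous degree bound makes this extension easy.

\begin{lemma}\label{lem:weighted}
Consider a network with at most $w$ edges, at most $w$ vertices, and degrees at most $w^{9/10}/2$.
Suppose its entries are Gaussian integers of modulus less than $2^B$, where $B\le 2^{w^{7/8}}$.
Then its value can be computed deterministically in time $2^{O(w/\sqrt{\log w})}$.
\end{lemma}

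\begin{proof}
Greedily partition the vertices into groups, closing a group once its total degree reaches $w^{9/10}/2$.
There are at most $g=4w^{1/10}+1$ groups, each of total degree at most $w^{9/10}$.
Merge each group into one vertex whose table is the product of the original tables.
This preserves the value, and the new entries have modulus less than $2^{wB}$.
Taking binary digits, write each new table as
\[
\sum_{\omega\in\{1,-1,i,-i\}}\ \sum_{0\le j<wB}\omega\,2^j\,T_{\omega,j}\,,
\]
where each $T_{\omega,j}$ has entries in $\bits$.
The value is linear in each table. So it is an explicit linear combination of
$(4wB)^g=2^{O(w^{39/40})}$ values, each of which is covered by Theorem~\ref{thm:contract}.
\end{proof}

\paragraph{Proof checking}
We use three standard tools. The first is the succinct form of the Cook--Levin theorem (see \cite{BFL91}).
It holds because membership of a clause in the tableau formula is decided by equalities,
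increments, and comparisons of coordinates, all of which have polynomial-size formulas.

\begin{lemma}\label{lem:cook}
Let $L\in\NP$. For each $N$ there are an integer $h=\Theta(\sqrt{\log N})$ and a 3-CNF $\Phi_N$,
with variables $v_p$ indexed by $p\in\bits^{h^2}$, such that $z\in\bits^N$ is in $L$ if and only if $\Phi_N$ has a
satisfying assignment whose first $N$ variables equal $z$.
For each $e\in\bits^3$, a Boolean formula $D_e(p_1,p_2,p_3)$ of size $\poly(h)$ decides whether $\Phi_N$ contains the clause
\[
(v_{p_1}=e_1)\vee(v_{p_2}=e_2)\vee(v_{p_3}=e_3)\,.
\]
Both $h$ and these formulas are computable from $N$ in time $\poly(\log N)$.
\end{lemma}

For a finite field $\F$ and $g\colon\F^m\to\F$, let $\Delta_d(g)$ be the expected distance of the function
$\tau\mapsto g(x+\tau y)$ from the nearest univariate polynomial of degree at most $d$, for uniform $x,y\in\F^m$.

\begin{theorem}[Low-degree test \cite{ALMSS98,FS95}]\label{thm:ldt}
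There are absolute constants $\alpha\ge1$ and $\delta_0>0$ such that, if $|\F|\ge\alpha d^3$ and
$\Delta_d(g)\le\delta_0$, then $g$ is within distance $\alpha\Delta_d(g)$ of a polynomial of total degree at most $d$.
\end{theorem}

\begin{theorem}[PCPs of proximity \cite{BGHSV06,DR06}]\label{thm:pcpp}
For every $\eta>0$ there are a constant $q$ and a polynomial-time algorithm that maps a Boolean circuit $\Gamma$ to
a list of constraints indexed by the strings of some length $O(\log|\Gamma|)$.
Each constraint reads $q$ bits from an input $W$ of $\Gamma$ and an auxiliary string.
If $\Gamma$ accepts $W$, then some auxiliary string satisfies every constraint.
If $W$ has distance more than $\eta$ from every accepted input, then every auxiliary string violates at least
half of the constraints.
\end{theorem}

\paragraph{A constructive hierarchy}
Fortnow and Santhanam \cite{FS16} proved a time hierarchy that holds at all large lengths against machines making few guesses.
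We use its constructive version.

\begin{theorem}[\cite{CLW20}]\label{thm:refuter}
For every integer $k\ge1$ there is a language $L_k\in\NTIME[N^k]$ with the following property.
Let $M$ be a nondeterministic machine that runs in time $o(N^k)$ and guesses at most $N/10$ bits.
Then a polynomial-time algorithm with a SAT oracle, given $1^N$ for any sufficiently large $N$,
outputs a string $z\in\bits^N$ with $M(z)\ne L_k(z)$.
\end{theorem}

\section{Results}

We begin with the PCP, for which we need some terminology.
A \emph{test} applies Hadamard gates to some coin qubits and then uses classical reversible gates,
which leave the coins unchanged, to write addresses $a_1,\dots,a_q\in\bits^\ell$ into separate registers.
It receives one answer bit per address. A final reversible gate, which does not read the address registers,
computes its verdict.
A \emph{verifier} is a list of tests with rational probabilities.

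The construction runs as follows.
The prover supplies a vector of low-degree polynomials in $\Theta(\sqrt\ell)$ variables, over a field whose
elements have $\Theta(\sqrt\ell)$ bits.
A point on a line can then be computed one coordinate at a time with $O(\ell)$ wires in total.
The identities that these polynomials must satisfy at a random point $x$ are too expensive for a test to check,
so we hand them to a PCP of proximity.
If that inner proof system depended on $x$, a test would have to construct it.
We therefore use one fixed inner system and make an encoding of $x$ part of its input.
Each bit of this encoding is a parity, which a test can compute for itself.

\begin{lemma}\label{lem:pcp}
There are absolute constants $q,\kappa$ and $\theta>0$ such that the following holds for every $L\in\NP$.
There are a constant $\Lambda$ and a length $\ell=\ell(N)$ with $\log N\le\ell\le\Lambda\log N$ such that,
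for all large $N$, given $z\in\bits^N$ one can construct in time $N^\kappa$ a verifier $V_z$ with these properties.
\begin{enumerate}
\item Every test has $q$ addresses of length $\ell$, size at most $\kappa\ell$, and gates of arity at most $4\sqrt\ell$.
\item For every $a\in\bits^\ell$, we have $\sum_{i=1}^q\Pr[a_i=a]=q2^{-\ell}$.
\item If $z\in L$, then there is a function $\pi\colon\bits^\ell\to\bits$ such that $V_z$ always accepts the answers $\pi(a_i)$.
\item If $z\notin L$, then for every $p\colon\bits^\ell\to[0,1]$, the verifier rejects with probability at least $\theta$
when its queries are answered independently, the $i$-th answer being $1$ with probability $p(a_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $h$, $\Phi_N$, and $D_e$ from Lemma~\ref{lem:cook}.
Let $\Phi_z$ be $\Phi_N$ together with the $N$ unit clauses that set the first variables to $z$,
each written with its literal repeated three times.
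Set
\[
m=3h,\qquad d=4^h,\qquad \F=\mathrm{GF}(2^{7h}),\qquad
\eta=\min\Bigl\{\frac{\delta_0}{49},\frac{1}{800\alpha}\Bigr\}.
\]
For large $N$ we have $|\F|\ge\alpha d^3$, and every quantity of the form $2^{O(h)}$ is $N^{o(1)}$.

\paragraph{Arithmetization}
Identify a subset $H\subseteq\F$ of size $2^h$ with $\bits^h$, so that $H^h$ indexes the variables.
Write $x\in\F^m$ as $(x^{(1)},x^{(2)},x^{(3)})$ with each part in $\F^h$.

For each $e\in\bits^3$ we form a polynomial $\chi_e$ on $\F^m$ whose restriction to $H^m$ is the indicator of
the clauses of $\Phi_z$ with pattern $e$.
Each bit of an element of $H$ is given by a univariate polynomial of degree less than $2^h$.
Substituting these into the arithmetization of $D_e$ gives a polynomial $\widehat D_e$.
Let $U_e$ be the sum of the Lagrange basis polynomials of $H^m$ at the added unit clauses with pattern $e$,
and put $\chi_e=1-(1-\widehat D_e)(1-U_e)$.
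Then $\chi_e$ has degree at most $\poly(h)2^h$, and it can be evaluated by a Boolean circuit of size $N2^{O(h)}$.

Let $Z(\tau)=\prod_{u\in H}(\tau-u)$. For $x,y\in\F^m$, put
\[
\rho x=(x^{(2)},x^{(3)},x^{(1)}) \qquad\text{and}\qquad x'=(x^{(1)},y^{(2)},y^{(3)})\,.
\]
Consider functions $G\colon\F^m\to\F^{8m+1}$, with coordinates named $A$ and $Q_{e,j}$ for $e\in\bits^3$ and $j\le m$,
and the identities
\begin{align}
A(x)&=A(x')\,,\label{eq:one}\\
\chi_e(x)\,\bigl(A(x)-e_1\bigr)\bigl(A(\rho x)-e_2\bigr)\bigl(A(\rho^2x)-e_3\bigr)
&=\sum_{j=1}^m Z(x_j)\,Q_{e,j}(x)\qquad(e\in\bits^3)\,.\label{eq:two}
\end{align}
We claim that $z\in L$ if and only if some $G$ whose coordinates have degree at most $d$ satisfies them for all $x,y$.

If $z\in L$, interpolate a satisfying assignment by a polynomial in $x^{(1)}$ of degree at most $h2^h$, and call it $A$.
The left side of \eqref{eq:two} vanishes on $H^m$ and has degree at most $\poly(h)2^h\le d$.
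Dividing successively by $Z(x_1),\dots,Z(x_m)$ leaves remainder zero and gives quotients $Q_{e,j}$ of degree at most $d$ \cite{Alo99}.
Conversely, \eqref{eq:one} says that $A$ depends only on $x^{(1)}$.
On $H^m$, identity \eqref{eq:two} then says that each clause has a variable at which $A$ takes the satisfying Boolean value.
Replacing the non-Boolean values of $A$ by $0$ satisfies $\Phi_z$. This proves the claim.

\paragraph{Composition}
Let $\Enc\colon\F^{8m+1}\to\bits^\lambda$ be an efficiently constructible $\mathrm{GF}(2)$-linear code
with $\lambda=\poly(h)$ and distance at least $1/4$, such as a Reed--Solomon code concatenated with a Hadamard code.
We encode $x\in\F^m$ by first padding it with zeros.
For a table $T\colon\F^m\to\bits^\lambda$, let $W(x,y)$ be the string that lists, for every $\tau\in\F$, the six blocks
\[
T(x+\tau y),\quad T(x),\quad T(\rho x),\quad T(\rho^2x),\quad T(x'),\quad \Enc(x)\,.
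\]
Let $\Gamma$ be a circuit that accepts a string of $6|\F|$ blocks when all of the following hold:
\begin{itemize}
\item every block is a codeword, and the last five blocks are the same for all $\tau$;
\item each coordinate of the message in the first block is a polynomial in $\tau$ of degree at most $d$;
\item \eqref{eq:one} and \eqref{eq:two} hold when $G(x),G(\rho x),G(\rho^2x),G(x')$, and $x$ are read from the last five messages.
\end{itemize}
This circuit depends on $z$ but not on $x$ or $y$, and it has size $N2^{O(h)}\le N^2$.
Apply Theorem~\ref{thm:pcpp} to $\Gamma$ with parameter $\eta$.
After padding, $q$ is a power of two and the constraints are indexed by
$\Sigma=\bits^{\kappa_0\lceil\log N\rceil}$, for an absolute integer $\kappa_0\ge1$.

A \emph{basic proof} consists of a table $T$ and an auxiliary string $R(x,y)$ for every pair $x,y$.
The \emph{basic check} chooses $\sigma\in\Sigma$ and $x,y\in\F^m$ uniformly, and evaluates constraint $\sigma$ on
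$W(x,y)$ and $R(x,y)$.
If $z\in L$, then $T=\Enc\circ\,G$ and suitable auxiliary strings always pass.

\paragraph{Soundness}
We show that if a basic proof is rejected with probability less than $\eta/2$, then $z\in L$.
Let $G(x)$ be the message of a codeword nearest to $T(x)$.
Every other codeword has distance at least $1/8$ from $T(x)$.

By Theorem~\ref{thm:pcpp}, for at least a $1-\eta$ fraction of pairs $(x,y)$, the string $W(x,y)$ is within distance
$\eta$ of some string $W'$ accepted by $\Gamma$.
For such a pair, at most $8\eta\cdot6|\F|=48\eta|\F|<|\F|$ blocks of $W'$ carry a message other than the intended one,
namely the corresponding value of $G$ or, in the sixth block, $x$.
Each of the last five messages is repeated $|\F|$ times, so all five are the intended ones.
Hence $G$ satisfies \eqref{eq:one} and \eqref{eq:two} at $(x,y)$.
Moreover, $\tau\mapsto G(x+\tau y)$ is within distance $48\eta$ of a vector of polynomials of degree at most $d$.

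It follows that $\Delta_d(\langle u,G\rangle)\le49\eta$ for every $u\in\F^{8m+1}$.
By Theorem~\ref{thm:ldt}, $\langle u,G\rangle$ is within distance $49\alpha\eta$ of a polynomial $P_u$ of degree at most $d$.
For $b\in\F$, the polynomials $P_{bu+v}$ and $bP_u+P_v$ are within distance $147\alpha\eta<1-d/|\F|$,
so they are equal by the Schwartz--Zippel lemma.
Thus $P_u=\langle u,P\rangle$ for a single vector $P$ of polynomials.
Wherever $G(x)\ne P(x)$, at least half of all $u$ have $\langle u,G(x)\rangle\ne P_u(x)$.
Averaging over $u$ shows that $G$ and $P$ are within distance $98\alpha\eta$.

Each of $x,\rho x,\rho^2x,x'$ is uniform.
So $P$ satisfies \eqref{eq:one} and \eqref{eq:two} with probability at least $1-\eta-392\alpha\eta>1/2$.
These identities have degree at most $4d<|\F|/2$ in $(x,y)$, so they hold everywhere.
By the claim, $z\in L$.

\paragraph{The verifier}
It remains to make the queries uniform and to bound the size.
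Fix $\sigma$. Each of the $q$ bits read by constraint $\sigma$ is of one of three kinds:
\begin{enumerate}
\item[(a)] bit $j$ of $T(\xi(x,y))$, where $\xi$ is one of the surjective linear maps $x+\tau y$, $\rho x$, $\rho^2x$, $x'$;
\item[(b)] bit $j$ of $R(x,y)$;
\item[(c)] a bit of $\Enc(x)$.
\end{enumerate}
The kind, the index $j$, and the map $\xi$ do not depend on $x$ or $y$.
Call each pair $(\sigma,i)$ with $i\le q$ a \emph{slot}, and label it $(\mathrm a,j)$ or $(\mathrm b,j)$ according to the $i$-th bit read.
Label it $\bot$ instead if that bit is of kind (c), or if it repeats an earlier bit of the same constraint,
meaning that the kind, index, and map (if any) all agree.

An address is a slot together with an element of $\F^m\times\F^m$. Its length is
\[
\ell=\log(q|\Sigma|)+42h^2,
\]
which lies between $\log N$ and $\Lambda\log N$ for a constant $\Lambda$ depending on $L$.
The verifier chooses $\sigma$ uniformly and then, independently for each $i$, a uniform slot $s_i$ among those having
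the same label as $(\sigma,i)$.
The tuple $(\sigma,s_1,\dots,s_q)$ specifies a test.
That test chooses independent uniform $x,y,y_1,\dots,y_q\in\F^m$.
It sets $a_i=(s_i,\xi(x,y),y_i)$ if the label of $(\sigma,i)$ is of kind (a), with $\xi$ the map belonging to $(\sigma,i)$,
and it sets $a_i=(s_i,x,y)$ otherwise.
It evaluates constraint $\sigma$ on the answers, except that for a label $\bot$ it computes the bit of $\Enc(x)$
itself or reuses the earlier answer.

There are at most $|\Sigma|(q|\Sigma|)^q$ tests, and they can be listed with their probabilities in time $N^{O(1)}$,
with an absolute exponent.
A test computes $x+\tau y$, for a fixed $\tau$, using $m$ gates of arity $21h\le4\sqrt\ell$.
The coins, the slots, the other maps, and the parities take $O(q\ell)$ Hadamard, NOT, and CNOT gates.
The verdict takes one gate of constant arity. This proves property~1.

For a slot $s$, the sum $\sum_i\Pr[s_i=s]$ receives a contribution of $1/(|\Sigma|n_s)$ from each of the
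$n_s$ slots sharing its label. So the sum equals $1/|\Sigma|$.
In every test, the rest of $a_i$ is uniform in $\F^m\times\F^m$. This proves property~2.

For property~3, take a basic proof that always passes.
Let $\pi(s,x,y)$ be bit $j$ of $T(x)$, bit $j$ of $R(x,y)$, or $0$, according as $s$ has label
$(\mathrm a,j)$, $(\mathrm b,j)$, or $\bot$.

For property~4, use $p$ to sample a basic proof with independent bits.
Bit $j$ of $T(x)$ is $1$ with probability $\Ex_{s,y}p(s,x,y)$, where $s$ ranges over slots labeled $(\mathrm a,j)$.
Bit $j$ of $R(x,y)$ is $1$ with probability $\Ex_s p(s,x,y)$, where $s$ ranges over slots labeled $(\mathrm b,j)$.
Given $\sigma,x,y$, the bits used by $V_z$ have the same distribution as those read by the basic check,
unless two different maps $\xi$ used by the constraint agree at $(x,y)$.
That happens with probability at most $q^2/|\F|$.
So if $z\notin L$, then $V_z$ rejects with probability at least $\eta/2-q^2/|\F|\ge\eta/4$.
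We take $\theta=\eta/4$.
\end{proof}

Next we run this verifier on a quantum circuit.
For $0<\gamma\le1$, call an assisted circuit on $\ell$-bit inputs \emph{$\gamma$-small} if it has size at most
$\gamma\ell\sqrt{\log\ell}$, gates of arity at most $\ell^{5/6}$, and at most $\gamma\ell$ advice qubits.
We need finite descriptions whose gates are exactly unitary.
Call the circuit \emph{rational} if:
\begin{itemize}
\item each gate of dimension $D$ equals $2(I+S)^{-1}-I$ for a skew-Hermitian matrix $S$ with entries of modulus at most $D$;
\item the advice is the normalization of a vector $\psi$ with entries of modulus at most $1$;
\item the real and imaginary parts of all entries of $S$ and $\psi$ are multiples of $2^{-\ell^4}$.
\end{itemize}
A rational $\gamma$-small circuit, with its unused ancillas deleted, is described by $2^{\gamma\ell+o(\ell)}$ bits.

\begin{lemma}\label{lem:simulate}
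There is an absolute constant $K\ge1$ such that the following hold for every fixed $0<\gamma\le1$ and all large $\ell$.
\begin{enumerate}
\item For every $\gamma$-small circuit with postselection probability at least $2^{-\ell^3}$, there is a rational
$\gamma$-small circuit whose output probabilities differ from its own by at most $2^{-\ell}$ on every input.
\item Given a test from Lemma~\ref{lem:pcp} and the description of a rational $\gamma$-small circuit $C$, one can do the
following in time $2^{K\gamma\ell}$: check that the postselection probability is positive, and compute exactly the
probability that the test rejects when its queries are answered by independent runs of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, take a gate $U$ of dimension $D$.
After multiplying it by a global phase, we may assume that its eigenvalues are at angle at least $\pi/D$ from $-1$.
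Then $S=(I-U)(I+U)^{-1}$ is skew-Hermitian, $\|S\|\le\cot(\pi/(2D))\le D$, and $U=2(I+S)^{-1}-I$.
Round the real and imaginary parts of the entries of $S$ toward zero, which keeps $S$ skew-Hermitian,
and round the advice in the same way.
Since $\|(I+S)^{-1}\|\le1$ for every skew-Hermitian $S$, the gate moves by at most twice as much as $S$ in operator norm.
So, on every input, the final unnormalized state moves by at most $2^{-\ell^4+O(\ell)}$.
Its norm was at least $2^{-\ell^3/2}$, which gives the claim.

For the second part, let $Y$ be the unitary circuit consisting of $q$ copies of the preparation,
the address computation, $q$ copies of the evaluation, and the verdict gate.
Put an identity gate on any idle qubit.
For large $\ell$, the size $s$ of $Y$ satisfies
\[
\ell\le s\le q\gamma\ell\sqrt{\log\ell}+O(\ell)\le2q\gamma\ell\sqrt{\log\ell}\,.
\]
Let $|\Psi\rangle=\psi^{\otimes q}\otimes|0\cdots0\rangle$.
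Let $\Pi$ project all postselected qubits onto $0$, and let $\Pi'$ also project the verdict qubit onto ``reject.''
The coins are never changed, so we may regard them as measured.
The preparations do not interact with the coins, so conditioning on their success leaves the coins uniform and the
$q$ runs independent. The rejection probability is therefore
\begin{equation}\label{eq:ratio}
\frac{\langle\Psi|Y^\dagger\Pi'Y|\Psi\rangle}{\langle\Psi|Y^\dagger\Pi Y|\Psi\rangle}\,,
\end{equation}
and the denominator is nonzero exactly when $\psi\ne0$ and the postselection probability is positive.

Expand $|\Psi\rangle$ in the computational basis.
The numerator and denominator become linear combinations of at most $4^{q\gamma\ell}$ matrix entries each.
Each entry is the value of a network in the usual way \cite{MS08}, with one vertex for each gate of $Y$ and of $Y^\dagger$,
and three more per qubit for its ket, its projector or identity, and its bra.
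This network has at most $w=5s$ vertices, at most $w$ edges, and degrees at most $2\ell^{5/6}\le w^{9/10}/2$.

Scaling a gate by a positive number does not change \eqref{eq:ratio}.
By Cramer's rule, we can scale the gates so that all entries are Gaussian integers of
$2^{O(\ell^{5/6})}\le2^{w^{7/8}}$ bits.
Lemma~\ref{lem:weighted} now applies.
Since $w/\sqrt{\log w}\le10q\gamma\ell$, the total time is $2^{O(q\gamma\ell)}$, with an absolute implied constant.
\end{proof}

It matters here that postselection happens before the input arrives.
Otherwise each query would have its own normalization, and \eqref{eq:ratio} would weight the coins of the test unevenly.

We can now prove a lower bound against circuits that err on a small constant fraction of inputs.

\begin{theorem}\label{thm:mild}
There are constants $\delta,\gamma,\Lambda>0$ and a polynomial-time algorithm with a SAT oracle that, given $1^N$
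for large $N$, prints the truth table of a function $\pi_N\colon\bits^\ell\to\bits$ with
$\log N\le\ell\le\Lambda\log N$, such that every $\gamma$-small circuit $C$ with postselection probability at least
$2^{-\ell^3}$ satisfies
\[
\Pr[C(a)\ne\pi_N(a)]>\delta
\]
for uniformly random $a\in\bits^\ell$.
\end{theorem}

\begin{proof}
Let $L\in\NP$, take $\Lambda$ from Lemma~\ref{lem:pcp}, and fix a rational $\gamma$ with $0<\gamma\le1/(2K\Lambda)$.
Define a nondeterministic machine $M$ as follows.
On input $z\in\bits^N$, it guesses a rational $\gamma$-small circuit $C$ on $\ell$-bit inputs, and rejects if the
description is invalid or the postselection probability is zero.
It applies Lemma~\ref{lem:simulate} to every test of $V_z$ and so finds the probability that $V_z$ rejects the answers of $C$.
It accepts if this probability is less than $\theta$.
(At the finitely many lengths too small for the lemmas, it rejects.)

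The machine guesses at most $2^{\gamma\ell+o(\ell)}\le N^{1/2+o(1)}\le N/10$ bits.
There are at most $N^\kappa$ tests, and each takes time $2^{K\gamma\ell}\le N$.
So $M$ runs in time $O(N^{\kappa'})$ for a constant $\kappa'$ that \emph{does not depend on $L$}.
We may therefore fix an integer $k>\kappa'$ first and take $L$ to be the language $L_k$ of Theorem~\ref{thm:refuter}.

That theorem lets us find, for every large $N$, a string $z\in\bits^N$ with $M(z)\ne L(z)$.
By property~4 of Lemma~\ref{lem:pcp}, $M$ accepts no string outside $L$.
Hence $z\in L$, and $M$ rejects $z$ on every guess.
Let $\pi_N$ be the lexicographically first function whose answers $V_z$ always accepts.
It exists by property~3.
A candidate can be checked in time $2^{O(\ell)}=\poly(N)$ by trying all tests and all coins,
so $\pi_N$ can be found in polynomial time with a SAT oracle.

Put $\delta=\theta/(2q)$, and suppose some circuit as in the statement errs with probability at most $\delta$.
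By Lemma~\ref{lem:simulate}, some rational $\gamma$-small circuit errs with probability at most $\delta+2^{-\ell}$.
The verifier rejects only if an answer differs from $\pi_N$.
By property~2, this has probability at most $q(\delta+2^{-\ell})<\theta$.
Then $M$ accepts $z$, a contradiction.
\end{proof}

The main theorem follows by hardness amplification.
We use Levin's proof of the XOR lemma \cite{Lev87}, which we include to show that it runs the circuit only a
constant number of times.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there are a constant $c>0$ and a language $L\in\ENP$ such that the following holds for all
sufficiently large $n$.
Let $C$ be an assisted circuit on $n$-bit inputs with size at most $cn\sqrt{\log n}$, gates of arity at most $n^{4/5}$,
at most $cn$ advice qubits, and postselection probability at least $2^{-n^2}$. Then
\[
\Pr[C(x)=L(x)]<\tfrac12+\varepsilon
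\]
for uniformly random $x\in\bits^n$.
\end{theorem}

\begin{proof}
Take $\delta,\gamma,\Lambda$ from Theorem~\ref{thm:mild}.
Choose an integer $t\ge1$ with $(1-\delta/3)^t<2\varepsilon$ and an odd integer $r$ with $e^{-r\varepsilon^2/2}\le\delta/3$.
For inputs of length $n$, put $N=2^{\lfloor n/(t\Lambda)\rfloor}$, so that $\lfloor n/(t\Lambda)\rfloor\le\ell\le n/t$.
Define $L(x)=\pi_N(x_1)\oplus\dots\oplus\pi_N(x_t)$, where $x_1,\dots,x_t$ are the first $t$ blocks of $\ell$ bits of $x$,
and define $L$ arbitrarily at small lengths.
Since $\poly(N)=2^{O(n)}$, we have $L\in\ENP$.

Suppose $C$ succeeds with probability at least $1/2+\varepsilon$, and fix the unused input bits so as to preserve this.
Let $f=(-1)^{\pi_N}$, and let $g(x_1,\dots,x_t)$ be the expectation of $(-1)^{C(x)}$.
For $0\le i\le t$, define
\[
\beta_i=\max_{x_{i+1},\dots,x_t}\Bigl|\Ex_{x_1,\dots,x_i}\bigl[g(x_1,\dots,x_t)\,f(x_1)\cdots f(x_i)\bigr]\Bigr|\,.
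\]
Then $1\ge\beta_0\ge\dots\ge\beta_t\ge2\varepsilon$.
By the choice of $t$, some $i\ge1$ has $\beta_i\ge(1-\delta/3)\beta_{i-1}$.
Fix $x_{i+1},\dots,x_t$ attaining $\beta_i$, let $b$ be the sign of the expectation there, and set
\[
\varphi(a)=b\Ex_{x_1,\dots,x_{i-1}}\bigl[g(x_1,\dots,x_{i-1},a,x_{i+1},\dots,x_t)\,f(x_1)\cdots f(x_{i-1})\bigr]\,.
\]
The quantity $\beta_{i-1}-\varphi(a)f(a)$ is nonnegative and has mean at most $\beta_{i-1}\delta/3$.
By Markov's inequality, $\varphi(a)f(a)\ge\beta_{i-1}/2\ge\varepsilon$ for all but a $2\delta/3$ fraction of $a$.

On input $a$, consider a trial that samples $x_1,\dots,x_{i-1}$, runs $C$, and multiplies $(-1)^{C(x)}$ by
$bf(x_1)\cdots f(x_{i-1})$. Its expectation is $\varphi(a)$.
By Hoeffding's inequality, the majority of $r$ independent trials differs from $f(a)$ with probability at most
$2\delta/3+\delta/3=\delta$ over uniform $a$.
By averaging, we can fix all the samples, and with them the multipliers, without increasing this error.

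The result is an assisted circuit on $\ell$-bit inputs that computes $\pi_N$ with error at most $\delta$.
It consists of $r$ copies of $C$, NOT and CNOT gates that write their inputs, and one gate of arity $r+1$.
Its size is at most $r(cn\sqrt{\log n}+2n)+r+1$, and it has at most $rcn$ advice qubits.
Since $\ell=\Theta(n)$, it is $\gamma$-small when $c$ is a small enough constant and $n$ is large.
Its postselection probability is at least $2^{-rn^2}\ge2^{-\ell^3}$.
This contradicts Theorem~\ref{thm:mild}.
\end{proof}

A Boolean gate of fan-in two can be simulated by one reversible gate of arity three, and a coin by one Hadamard gate.
So the theorem specializes to the following.

\begin{corollary}
Some language in $\ENP$ requires $\Omega(n\sqrt{\log n})$ two-qubit gates for bounded-error quantum computation at
every sufficiently large input length.
The same bound holds for randomized Boolean circuits of fan-in two, and in both models it holds even if the circuit
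need only be correct with probability $0.51$ on a uniformly random input.
\end{corollary}

The proof does not reach arbitrary advice on as many qubits as the circuit has gates.
The machine $M$ writes down the advice vector, and this is what limits the advice to $cn$ qubits.
The alternative is to start from the maximally mixed state and postselect on a test of the advice, as in \cite{Aar06,Yir25}.
That takes a number of repetitions proportional to the number of advice qubits, which would make our networks quadratic in size.
Whether $\ENP$ has linear-size quantum circuits with unrestricted quantum advice remains open.

\end{document}
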